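\documentclass[11pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\per}{\mathcal{P}}
\newcommand{\leg}{\Lambda}
\newcommand{\dfn}[1]{\textbf{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The Finiteness of Anosov Flows]{The Finiteness of Anosov Flows on a Hyperbolic $3$-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
To understand how much of a $3$-dimensional Anosov flow is remembered by contact topology, we study Legendrian knots in the cyclic covers of the underlying manifold. An oriented Anosov flow is tangent to a positive and a negative contact structure. We show that on a hyperbolic manifold the isotopy classes of these two structures, taken separately, determine the flow up to orbit equivalence. The obstruction that drives the proof is a real-valued capacity for a two-component Legendrian link, defined by an action filtration. As an application, we prove that a closed orientable hyperbolic $3$-manifold carries only finitely many Anosov flows up to orbit equivalence.
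\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Context and Motivation}

This paper addresses the finiteness problem for Anosov flows: can a closed $3$-manifold carry infinitely many of them, no two of which are orbit equivalent? Here an \dfn{orbit equivalence} is a homeomorphism that sends orbits to orbits. We do not ask it to preserve the direction of time, a convention that changes any count by at most a factor of two. Our flows are smooth, which costs nothing by structural stability.

Finiteness on torus bundles and circle bundles goes back to the classifications of Plante \cite{plante} and Ghys \cite{ghys}. There is no universal bound on the number of flows, either on toroidal manifolds \cite{bby} or on hyperbolic ones \cite{beguin-yu}.

The closest earlier work brings in contact topology. Barthelm\'e and Mann, together with Bowden, proved finiteness for Anosov \emph{Reeb} flows \cite{barthelme-mann}. They recover the free homotopy classes of periodic orbits from contact homology, show that these classes determine the flow, and appeal to the finiteness theorem of Colin, Giroux, and Honda \cite{cgh}. By a theorem of Marty \cite{marty}, this settles the problem for $\rr$-covered flows. Zung \cite{zung} extended the Reeb-theoretic approach to pseudo-Anosov flows with positive Birkhoff sections on rational homology spheres. Barthelm\'e, Frankel, and Mann \cite{bfm} showed that periodic classes determine the flow in much greater generality, including on all hyperbolic manifolds.

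An Anosov flow that is not $\rr$-covered is never a Reeb flow. Under an orientability assumption, however, every Anosov flow is \emph{tangent} to two contact structures $\xi_+$ and $\xi_-$, as Mitsumatsu \cite{mitsumatsu} and Eliashberg and Thurston \cite{et} discovered. These structures bound a Liouville domain $[-1,1] \times M$, whose invariants are studied in \cite{beiner, clmm}. Bowden and Massoni \cite{bowden-massoni} proved that this domain is an invariant of oriented orbit equivalence. We go in the opposite direction, and recover the flow from the two boundary components alone.

\subsection{Results}
\label{ssec:results}

Our main result solves the finiteness problem for orientable hyperbolic manifolds, with no hypothesis on the flow.

\begin{thm} \label{thm:finite}
A closed orientable hyperbolic $3$-manifold carries only finitely many Anosov flows, up to orbit equivalences isotopic to the identity.
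\end{thm}

Finiteness comes from a rigidity statement. Call an Anosov flow \dfn{oriented} if the manifold is oriented and both weak foliations are co-orientable. A \dfn{supporting pair} for the flow consists of a positive contact structure $\xi_+$ and a negative contact structure $\xi_-$ that meet transversally along the direction of the flow.

\begin{thm} \label{thm:rigid}
Let $\varphi$ and $\varphi'$ be oriented Anosov flows on a closed hyperbolic $3$-manifold, with supporting pairs $(\xi_+,\xi_-)$ and $(\xi'_+,\xi'_-)$. If $\xi_+$ is isotopic to $\xi'_+$ and $\xi_-$ is isotopic to $\xi'_-$, then there is an orbit equivalence between $\varphi$ and $\varphi'$ that is isotopic to the identity.
\end{thm}

The two isotopies are unrelated, and need not keep the contact structures transverse. This freedom is what allows us to count flows by counting contact structures. Theorem~\ref{thm:rigid-general} gives a version for other manifolds. We also obtain a converse, up to the direction of time, to the theorem of Bowden and Massoni.

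\begin{cor} \label{cor:liouville}
If two oriented Anosov flows on a closed hyperbolic $3$-manifold $M$ induce homotopic Liouville structures on $[-1,1] \times M$, then they are orbit equivalent.
\end{cor}

We do not settle the finiteness problem for toroidal manifolds or for pseudo-Anosov flows with singular orbits; see Remark~\ref{rem:limits}.

\subsection{Tools}
\label{ssec:tools}

A periodic orbit is Legendrian for both members of a supporting pair, and the two contact framings agree. We will show that this property characterizes the periodic classes once we pass to a cyclic cover. For $1 \neq g \in \pi_1(M)$, write $M_g = \widetilde{M}/\langle g \rangle$. A knot in $M_g$ is a \dfn{core} if it generates $\pi_1(M_g)$ and its complement has abelian fundamental group. The hypothesis of finite branching below is defined in Section~\ref{ssec:flows}, and always holds on a hyperbolic manifold.

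\begin{thm} \label{thm:detect}
Let $\varphi$ be an oriented Anosov flow with finite branching on a closed $3$-manifold $M$, and let $(\xi_+,\xi_-)$ be a supporting pair. For $1 \neq g \in \pi_1(M)$, the following are equivalent:
\begin{enumerate}
\item The free homotopy class of $g$ or of $g^{-1}$ contains a (possibly multiply covered) periodic orbit.
\item There are cores $\leg_\pm \subset M_g$, Legendrian for the lifts of $\xi_\pm$, that are smoothly isotopic as framed knots when given their contact framings.
\end{enumerate}
\end{thm}

If $g$ is not periodic, then the orbits in $M_g$ form an annulus, and Legendrian knots for $\xi_\pm$ have fronts in that annulus. Results of Kanda \cite{kanda} and Ghiggini \cite{ghiggini} show that under (2), both fronts can be deformed to round circles. The deformations do not respect the stable and unstable foliations, so we need a quantity that survives them and still controls the original fronts.

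That quantity has an analogue in the framework of Sabloff and Traynor \cite{st}. They use an action filtration to assign capacities to homology classes of a Legendrian. Each capacity is the height of a Reeb chord, and capacities are monotone along Lagrangian cobordisms. Applied to the chords between the components of a link, this restricts how one component can move relative to the other. We apply a similar mechanism to the link formed by a Legendrian knot and a cosphere fiber, and we move the fiber along a stable or unstable leaf. We need only the sign of the change in capacity, rather than the length estimates of \cite{st}.

Our capacities are built from generating families, a possibility also noted in \cite{st}. In that form they are Viterbo's min-max values \cite{viterbo}, which Traynor used for links in $J^1S^1$ \cite{traynor}. Their monotonicity and their use for wave fronts in the plane are due to Colin, Ferrand, and Pushkar \cite{cfp} and to Chernov and Nemirovski \cite{cn}. The latter authors also combined them with a classification of Legendrian links. The passage from periodic classes to finiteness follows the strategy of \cite{barthelme-mann}.

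Section~\ref{sec:background} collects what we need about Anosov flows and supporting pairs. Section~\ref{sec:covers} describes the cyclic covers, and Section~\ref{sec:capacity} develops the capacity. The results stated above are proved in Section~\ref{sec:applications}.

\section{Anosov Flows and Supporting Pairs}
\label{sec:background}

In this section, we fix notation, state the results that we quote, and identify the members of a supporting pair with spaces of contact elements. Throughout, $M$ is a closed, connected, oriented $3$-manifold.

\subsection{Notation for Anosov Flows}
\label{ssec:flows}

Let $\varphi$ be an Anosov flow on $M$, generated by the vector field $X$. The \dfn{orbit space} $\orb$ is the quotient of the universal cover $\widetilde{M}$ by the lifted flow. The following facts are standard \cite{barbot:orbit, fenley:anosov}.
\begin{itemize}
\item The space $\orb$ is a plane, and $\pi: \widetilde{M} \to \orb$ is a smooth principal $\rr$-bundle. In particular, $\pi_1(M)$ is torsion-free.
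\item The weak foliations descend to transverse $\pi_1(M)$-invariant foliations of $\orb$, with continuous tangent line fields $E^s$ and $E^u$. Every leaf is a properly embedded smooth line.
\item A non-trivial element of $\pi_1(M)$ that preserves a leaf fixes a point of that leaf.
\end{itemize}
Define the set of \dfn{periodic classes} by
\[ \per(\varphi) = \{ g \in \pi_1(M) \setminus \{1\} \;:\; g \text{ fixes a point of } \orb \}. \]
These are exactly the elements that satisfy condition (1) of Theorem~\ref{thm:detect}.

Since $M$ is oriented, $\pi_1(M)$ preserves the orientation of $\orb$. By Brouwer's theorem, an orientation-preserving homeomorphism of the plane with a periodic point has a fixed point. Thus, for every $k \neq 0$,
\begin{equation} \label{eq:powers}
g \in \per(\varphi) \iff g^k \in \per(\varphi).
\end{equation}

Two leaves of a foliation of $\orb$ are \dfn{non-separated} if they are limits of a common sequence of leaves. The flow has \dfn{finite branching} if neither foliation contains an infinite family of pairwise non-separated leaves. Infinite branching forces an incompressible torus transverse to the flow \cite{fenley:branching}, and so does the failure of transitivity \cite{brunella}. Hence:

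\begin{thm}[\cite{brunella, fenley:branching}] \label{thm:hyperbolic}
An Anosov flow on a closed oriented hyperbolic $3$-manifold is transitive and has finite branching.
\end{thm}

Periodic classes are a complete invariant for such flows.

\begin{thm}[\cite{bfm}] \label{thm:bfm}
Let $\varphi$ and $\varphi'$ be transitive Anosov flows on $M$ with finite branching. If $\per(\varphi) = \per(\varphi')$, then there is an orbit equivalence between them that is isotopic to the identity.
\end{thm}

The theorem in \cite{bfm} applies to all transitive flows without a ``tree of scalloped regions.'' The boundary of a scalloped region contains an infinite family of non-separated leaves, so finite branching excludes these.

\subsection{Supporting Pairs and Contact Elements}
\label{ssec:pairs}

Suppose now that $\varphi$ is oriented. It then has a supporting pair $(\xi_+,\xi_-)$, and both structures are tight \cite{et, mitsumatsu}. We use the same symbols for their lifts to covers of $M$, and we fix $\pi_1(M)$-invariant orientations of $E^s$ and $E^u$.

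For a surface $\Sigma$, let $S^*\Sigma$ be the bundle of rays of non-zero covectors, with its canonical contact structure. The following description is well known; we include a proof because the signs matter.

\begin{lem} \label{lem:develop}
There are $\pi_1(M)$-equivariant contact embeddings
\[ \delta_\pm: (\widetilde{M}, \xi_\pm) \to S^*\orb \]
that cover $\pi$. The covectors in both images are positive on $E^u$. Those in one image are positive on $E^s$, and those in the other are negative on $E^s$.
\end{lem}

\begin{proof}
As $\xi_\pm$ contains $X$, the plane $\xi_\pm(m)$ projects to a line $l_\pm(m)$ in $T_{\pi(m)}\orb$. In local coordinates $(x_1,x_2,t)$ with $X = \partial_t$, a plane field containing $X$ has the form
\begin{equation} \label{eq:local}
\ker \left( \cos \nu \, dx_1 + \sin \nu \, dx_2 \right).
\end{equation}
It is contact exactly when $\partial_t \nu \neq 0$, and the sign of $\partial_t \nu$ decides whether it is positive or negative. Thus, as $m$ moves along an orbit, $l_+(m)$ and $l_-(m)$ turn with non-zero speed in opposite directions. They never coincide.

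The two lines cut the projective line of $T_{\pi(m)}\orb$ into two closed arcs. One of them, $I(m)$, shrinks into its own interior as $m$ moves forward. By the compactness of $M$, the arc $I(\varphi^t m)$ contains a line whose angle with $E^u$, measured at $\varphi^t m$, is bounded below independently of $t$. By the Anosov property, these lines converge to $E^s$ in $T_{\pi(m)}\orb$ as $t \to \infty$. Hence $E^s \in I(m)$. As this holds at every point of the orbit, $E^s$ lies in the interior of $I(m)$. Reversing time shows that $E^u$ lies in the interior of the other arc.

Let $\delta_\pm(m)$ be the ray that annihilates $l_\pm(m)$ and is positive on $E^u$. The sign of $\delta_\pm$ on $E^s$ is constant by connectedness, and the two signs differ because $l_+$ and $l_-$ separate $E^s$ from $E^u$. By (\ref{eq:local}), each $\delta_\pm$ is a local contactomorphism. Along an orbit it is monotone and confined to a proper arc of the fiber, so it is injective.
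\end{proof}

Finally, we record the source of all finiteness in this paper.

\begin{thm}[\cite{cgh}] \label{thm:cgh}
A closed oriented atoroidal $3$-manifold carries only finitely many isotopy classes of positive tight contact structures.
\end{thm}

Reversing the orientation gives the same statement for negative structures.

\section{Constructions in Cyclic Covers}
\label{sec:covers}

In this section, we examine $M_g$ for an oriented Anosov flow $\varphi$. A periodic class supplies a Legendrian core, while a non-periodic class supplies an annulus in which fronts can be drawn.

\subsection{Periodic Classes}

\begin{lem} \label{lem:periodic}
If $g \in \per(\varphi)$, then $M_g$ contains a core that is Legendrian for both $\xi_+$ and $\xi_-$ and whose two contact framings agree.
\end{lem}

\begin{proof}
Let $g$ fix $o \in \orb$, and let $K \subset M_g$ be the quotient of the orbit $\pi^{-1}(o)$. This is a knot that generates $\pi_1(M_g)$. Its complement is covered by $\pi^{-1}(\orb \setminus \{o\})$, so there is an exact sequence
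\[ 1 \to \pi_1(\orb \setminus \{o\}) \to \pi_1(M_g \setminus K) \to \langle g \rangle \to 1. \]
Since $g$ preserves the orientation of $\orb$, it acts trivially on $\pi_1(\orb \setminus \{o\}) \cong \zz$. The middle group is therefore $\zz^2$. The planes $\xi_+$ and $\xi_-$ meet transversally along the tangent line of $K$, so they induce the same framing.
\end{proof}

\subsection{Non-Periodic Classes}

We will use the existence of axes for actions on leaf spaces \cite{barbot:axis, fenley:tori}: if a homeomorphism $g$ of the plane preserves a foliation but none of its leaves, then there is a leaf $\ell$ such that $g\ell$ separates $\ell$ from $g^2\ell$.

\begin{prop} \label{prop:annulus}
Suppose that $\varphi$ has finite branching and that $1 \neq g \notin \per(\varphi)$. Then $\langle g \rangle$ acts freely and properly on $\orb$, and $Q = \orb / \langle g \rangle$ is an open annulus. Every stable or unstable leaf projects to a properly embedded line in $Q$.
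\end{prop}

\begin{proof}
By (\ref{eq:powers}), no non-trivial power of $g$ fixes a point, and hence none preserves a leaf. Choose either foliation, and take a leaf $\ell$ such that $g\ell$ separates $\ell$ from $g^2\ell$. Let $H$ be the closed half-plane bounded by $\ell$ that contains $g\ell$. The half-plane $gH$ contains $g^2\ell$, so it misses $\ell$, and thus $gH \subset \operatorname{int} H$.

We claim that $Z = \bigcap_k g^kH$ is empty. If not, its frontier is a non-empty $g$-invariant union of leaves. Let $x$ be a point of the frontier. Any connected neighborhood of $x$ meets both $g^kH$ and its complement for all large $k$, and so meets $g^k\ell$. The leaves of the frontier are therefore all limits of the sequence $g^k\ell$. By finite branching there are finitely many of them, so a power of $g$ preserves one. This contradiction proves the claim. The same argument, applied to $g^{-1}$ and the other half-plane, shows that $\bigcup_k g^kH = \orb$.

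The strips $g^kH \setminus g^{k+1}H$ thus partition $\orb$, and a compact set $B \subset \orb$ meets only finitely many of them. Hence the action is proper. The quotient is an orientable surface with fundamental group $\zz$, that is, an annulus.

A leaf of the chosen foliation lies in a single strip, so it meets only finitely many translates of $B$, each in a compact set. Its projection to $Q$ is therefore injective and proper. Repeating the argument with the other foliation completes the proof.
\end{proof}

In the situation of the proposition, $M_g \to Q$ is a principal $\rr$-bundle, so $M_g \cong Q \times \rr$ is an open solid torus. Lemma~\ref{lem:develop} yields contact embeddings
\begin{equation} \label{eq:delta}
\delta_\pm: (M_g, \xi_\pm) \to S^*Q
\end{equation}
that cover the projection to $Q$. Choose coordinates $(\theta, r) \in S^1 \times \rr$ on $Q$, and let $K_0 \subset M_g$ be a section over the circle $\{r=0\}$.

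\begin{lem} \label{lem:core}
Every core in $M_g \cong Q \times \rr$ is smoothly isotopic to $K_0$.
\end{lem}

\begin{proof}
Identify $M_g$ with the complement of an unknot $A \subset S^3$. For a core $K$, the link $K \cup A$ has abelian group, so it is the Hopf link \cite{neuwirth}. Its exterior is $T^2 \times [0,1]$. Thus $K$ is isotopic in $M_g$ to a curve on the boundary of a tubular neighborhood of $A$. This curve runs once around the complementary solid torus, and hence is isotopic to $K_0$.
\end{proof}

\subsection{Twisting Numbers}

The cosphere bundle $S^*Q$ has coordinates $(\theta, r, \nu) \in S^1 \times \rr \times S^1$ and contact form $\cos \nu \, dr + \sin \nu \, d\theta$. We orient it by its contact structure. For $w \in \zz$, let
\[ \Gamma_w = \{ r = 0,\ \nu = w\theta \}. \]
The curve $C = \Gamma_0$ is Legendrian; it is the conormal lift of the circle $\{r=0\}$, co-oriented by $dr$. The \dfn{antipodal map} $\nu \mapsto \nu + \pi$ preserves the contact structure.

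\begin{thm}[\cite{ghiggini, kanda}] \label{thm:twist}
Let $L \subset S^*Q$ be a Legendrian knot. Suppose that $L$, with its contact framing, is smoothly isotopic to $\Gamma_w$, with the framing obtained from $\partial_\nu$ by adding $n$ right-handed twists. Then $n \leq -|w|$. If $n = 0$, then $L$ is Legendrian isotopic to $C$ or to its antipodal image.
\end{thm}

The inequality is Kanda's, and the case of equality is part of Ghiggini's classification of linear Legendrian curves. Both are stated for $T^3 = S^*T^2$. To obtain the version above, make $r$ periodic with a period large enough to contain the smooth isotopy, and lift the resulting Legendrian isotopy back to $S^*Q$. The case $n = w = 0$ is also contained in the classification of helix links by Ding and Geiges \cite{ding-geiges}.

\begin{ex} \label{ex:suspension}
For the suspension of a linear Anosov map of $T^2$ with positive eigenvalues, $\orb$ is $\rr^2$ with its horizontal and vertical foliations. The lines $l_\pm$ sweep out all positive slopes for one contact structure and all negative slopes for the other. A non-trivial class $g$ in the fiber acts by a translation that is neither horizontal nor vertical. A straight line in the direction of this translation closes up in $Q$, and it is the front of a Legendrian core with $n=0$ for exactly one of $\xi_+$ and $\xi_-$. The capacity will show that no front, however complicated, achieves $n = 0$ for the other.
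\end{ex}

\section{Capacities from Generating Families}
\label{sec:capacity}

In this section, we fix a Legendrian knot $L \subset S^*Q$ that is Legendrian isotopic to $C$. We will build a continuous function on $Q$ whose zero set lies in the front of $L$ and separates the two ends of $Q$. Even though the front may have many cusps and crossings, this zero set will behave like a co-oriented circle.

\subsection{Generating Families and Reeb Chords}

Identify $Q$ with $\rr^2 \setminus \{0\}$ by $(\theta,r) \mapsto e^{r+i\theta}$. Write points of $S^*\rr^2$ as pairs $(x,u)$, where $u$ is a unit vector, and use the contact form $\langle u, dx \rangle$. The hodograph transformation
\[ (x,u) \mapsto \left(u, \, \langle x, iu \rangle, \, \langle x, u \rangle \right) \]
identifies $S^*\rr^2$ with $J^1S^1$ and preserves the contact forms. It sends the fiber $S^*_x\rr^2$ to the $1$-jet of $u \mapsto \langle x, u \rangle$, and it sends $C$ to the $1$-jet of the constant function $1$.

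Let $L_\tau \subset S^*Q$ be a Legendrian isotopy from $L_0 = C$ to $L_1 = L$. By Chekanov's theorem \cite{chekanov}, there is a path of generating families
\[ F_\tau: E = S^1 \times \rr^N \to \rr, \qquad F_\tau(u,e) = q(e) + f_\tau(u,e). \]
Here $q$ is a non-degenerate quadratic form, and $f_\tau$ is bounded, has bounded gradient, and varies continuously in the uniform norm. That $F_\tau$ generates $L_\tau$ means that
\[ L_\tau = \{ (u, \partial_u F_\tau, F_\tau) \;:\; \partial_e F_\tau = 0 \} \subset J^1S^1. \]

Set $F = F_1$. For $x \in \rr^2$, the \dfn{difference function} of the pair $(L, S^*_x\rr^2)$ is
\[ D_x(u,e) = \langle x, u \rangle - F(u,e). \]
A critical point $(u,e)$ of $D_x$ with critical value $h$ determines a point $(x',u) \in L$ such that
\begin{equation} \label{eq:chord}
x = x' + hu.
\end{equation}
In other words, the critical values of $D_x$ are the signed heights of the Reeb chords between $L$ and $S^*_x\rr^2$. In particular, a critical point at level $0$ satisfies $(x,u) \in L$.

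\subsection{The Fundamental Capacity}

Filter $E$ by the sublevel sets $E_x^w = \{D_x \leq w\}$, and write $E^{-\infty}$ for any sufficiently negative one. With $\zz/2$ coefficients, the Thom isomorphism identifies $H_*(E, E^{-\infty})$ with a shifted copy of $H_*(S^1)$. Let $\mu$ be the class corresponding to the fundamental class of $S^1$.

\begin{defn}
The \dfn{fundamental capacity} of $L$ at $x \in \rr^2$ is
\[ c(x) = \inf \left\{ w \;:\; \mu \in \operatorname{im} \left( H_*(E_x^w, E^{-\infty}) \to H_*(E, E^{-\infty}) \right) \right\}. \]
\end{defn}

As for any such min-max value \cite{viterbo}, $c(x)$ is a critical value of $D_x$, and it is $1$-Lipschitz with respect to uniform changes in $D_x$. In particular, $c$ is continuous.

\begin{lem} \label{lem:ends}
The capacity is negative near $0$ and positive outside a compact subset of $\rr^2$.
\end{lem}

\begin{proof}
The min-max value of $\mu$ for the function $\langle x, u \rangle - q(e)$ is $\max_u \langle x, u \rangle = |x|$. Hence $c(x) \geq |x| - \sup |f_1|$, which proves the second claim.

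For the first, let $c_\tau$ be the capacity defined by $F_\tau$. Since $C$ consists of the points $(u,u)$, Equation~(\ref{eq:chord}) gives $c_0(0) = -1$. No $L_\tau$ meets the fiber over $0$, so $c_\tau(0)$ never vanishes. By continuity in $\tau$, we have $c(0) < 0$.
\end{proof}

\subsection{Monotonicity}

A $C^1$ path $\gamma: \rr \to Q$ is \dfn{positive} for $L$ if every covector of $L$ that lies over a point $\gamma(s)$ is positive on $\gamma'(s)$. The next lemma plays the role of the monotonicity theorem of \cite{st}; compare \cite{cn, cfp}.

\begin{lem} \label{lem:mono}
If $\gamma$ is positive for $L$, then $c \circ \gamma$ is strictly increasing near each of its zeros.
\end{lem}

\begin{proof}
Suppose that $c(\gamma(0)) = 0$, and write $D_s = D_{\gamma(s)}$. We have
\[ \partial_s D_s(u,e) = \langle \gamma'(s), u \rangle. \]
At $s = 0$ this function is bounded. By (\ref{eq:chord}) and the positivity of $\gamma$, it is positive at every critical point of $D_0$ at level $0$.

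Consider the bounded vector field $Y = \kappa \nabla D_0 / (1 + |\nabla D_0|)$. Since $|\nabla D_0| \geq 1$ outside a compact set, a large choice of $\kappa$ makes $\partial_s D_s + dD_s(Y)$, at $s=0$, greater than $1$ outside that set and positive on all of $\{D_0 = 0\}$. The functions $D_s$, $\partial_s D_s$, and $\nabla D_s$ depend continuously on $s$ in the uniform norm. Hence there are $a, \epsilon > 0$ such that
\begin{equation} \label{eq:rate}
\partial_s D_s + dD_s(Y) \geq a \quad \text{whenever } |s| \leq \epsilon \text{ and } |D_s| \leq \epsilon.
\end{equation}

Take $s < s'$ close to $0$, and let $|w| < \epsilon/2$. By (\ref{eq:rate}), the flow of $-Y$ for time $s'-s$ carries $\{D_{s'} \leq w\}$ into $\{D_s \leq w - a(s'-s)\}$. This flow maps each sublevel set of $D_0$ into itself, so it induces the identity on $H_*(E,E^{-\infty})$. Letting $w$ decrease to $c(\gamma(s'))$, we obtain
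\[ c(\gamma(s)) \leq c(\gamma(s')) - a(s'-s). \qedhere \]
\end{proof}

We say that a path $\gamma: \rr \to Q$ \dfn{runs upward} if $r(\gamma(s)) \to \pm\infty$ as $s \to \pm\infty$, and that it \dfn{runs downward} if its reverse runs upward. The two lemmas combine to give our obstruction.

\begin{prop} \label{prop:one-way}
Let $L \subset S^*Q$ be Legendrian isotopic to $C$.
\begin{enumerate}
\item There is a point $x \in Q$ such that every proper path through $x$ that is positive for $L$ runs upward.
\item No path that is positive for $L$ runs downward.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:ends}, $c$ is negative for $r \ll 0$ and positive for $r \gg 0$. By Lemma~\ref{lem:mono}, $c$ has at most one zero along a positive path, and it is negative before that zero and positive after it. This proves (2).

For (1), let $x$ be any zero of $c$ in $Q$. Each end of a proper path through $x$ converges to an end of $Q$, and the sign of $c$ tells us which one.
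\end{proof}

\section{Applications}
\label{sec:applications}

With the covers described and the obstruction in hand, we prove Theorem~\ref{thm:detect} in Section~\ref{ssec:detect}, Theorem~\ref{thm:rigid} and its corollary in Section~\ref{ssec:rigid}, and Theorem~\ref{thm:finite} in Section~\ref{ssec:finite}.

\subsection{Detecting Periodic Orbits}
\label{ssec:detect}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
Lemma~\ref{lem:periodic} shows that (1) implies (2). For the converse, suppose that cores $\leg_\pm$ as in (2) exist, but that $g \notin \per(\varphi)$. Proposition~\ref{prop:annulus} provides the annulus $Q$ and the embeddings $\delta_\pm$ of (\ref{eq:delta}). Set $L_\pm = \delta_\pm(\leg_\pm)$.

We first identify the Legendrian isotopy classes of $L_\pm$. By Lemma~\ref{lem:core}, the framed knot $\leg_+$ is isotopic to $K_0$, framed by the flow direction $X$ with some number $n$ of additional right-handed twists. By hypothesis, the same is true of $\leg_-$, with the same $n$. Handedness here refers to the orientation of $M$.

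The map $\delta_\pm$ sends $K_0$ to a section of $S^*Q$ over $\{r=0\}$, and it sends $X$ to a non-zero multiple of $\partial_\nu$. Such a section is isotopic through sections to some $\Gamma_w$, and $\partial_\nu$ frames each knot in the isotopy. Since $\xi_+$ is positive and $\xi_-$ is negative, $\delta_+$ preserves orientation and $\delta_-$ reverses it. Theorem~\ref{thm:twist} therefore applies to $L_+$ with $n$ twists and to $L_-$ with $-n$ twists, and it yields
\[ n \leq 0 \quad \text{and} \quad -n \leq 0. \]
Thus $n=0$. After replacing either knot by its antipodal image if necessary, both $L_+$ and $L_-$ are Legendrian isotopic to $C$.

We next compare signs. By Lemma~\ref{lem:develop}, the covectors of $L_+$ have a constant sign on $E^s$ and a constant sign on $E^u$, as do those of $L_-$. The product of the two signs for $L_+$ is opposite to the product for $L_-$, and the antipodal map does not change these products. Hence $L_+$ and $L_-$ have opposite signs on one of the two foliations. Orient that foliation so that the covectors of $L_+$ are positive on it. Each of its leaves is then positive for $L_+$, and the reverse of each leaf is positive for $L_-$.

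Let $\gamma$ be the leaf through the point that Proposition~\ref{prop:one-way}(1) provides for $L_+$. It is proper by Proposition~\ref{prop:annulus}, so it runs upward. Its reverse is positive for $L_-$ and runs downward, contradicting Proposition~\ref{prop:one-way}(2).
\end{proof}

\subsection{Recovering a Flow from Its Contact Structures}
\label{ssec:rigid}

Condition (2) of Theorem~\ref{thm:detect} makes no reference to the relative position of $\xi_+$ and $\xi_-$. This observation gives the general form of Theorem~\ref{thm:rigid}.

\begin{thm} \label{thm:rigid-general}
Let $\varphi$ and $\varphi'$ be oriented Anosov flows with finite branching on $M$, with supporting pairs $(\xi_+,\xi_-)$ and $(\xi'_+,\xi'_-)$. If $\xi_+$ is isotopic to $\xi'_+$ and $\xi_-$ is isotopic to $\xi'_-$, then $\per(\varphi) = \per(\varphi')$. If the flows are also transitive, then there is an orbit equivalence between them that is isotopic to the identity.
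\end{thm}

\begin{proof}
Let $g \in \per(\varphi')$, and let $K \subset M_g$ be the core that Lemma~\ref{lem:periodic} provides for $\varphi'$. Choose isotopies $f^t_\pm$ of $M$ that start at the identity and whose time-one maps carry $\xi'_\pm$ to $\xi_\pm$. Lift them to isotopies of $M_g$ that start at the identity.

The knots $\leg_\pm = f^1_\pm(K)$ are cores, and they are Legendrian for $\xi_\pm$. With its contact framing, $\leg_\pm$ is isotopic to $K$ framed by $\xi'_\pm$. The two framings of $K$ agree, so Theorem~\ref{thm:detect} shows that $g \in \per(\varphi)$. Exchanging the flows gives $\per(\varphi) = \per(\varphi')$, and the last statement follows from Theorem~\ref{thm:bfm}.
\end{proof}

Theorem~\ref{thm:rigid} is the combination of Theorems~\ref{thm:hyperbolic} and \ref{thm:rigid-general}.

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
The Liouville structure of an oriented Anosov flow induces a supporting pair on the boundary components $\{\pm 1\} \times M$ \cite{clmm, mitsumatsu}. A homotopy of Liouville structures restricts to a path of contact structures on each component. Gray's theorem turns these paths into isotopies, and Theorem~\ref{thm:rigid} applies.
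\end{proof}

\subsection{Counting Anosov Flows}
\label{ssec:finite}

It remains to remove the assumption that the weak foliations are co-orientable. Let $M$ be a closed oriented hyperbolic $3$-manifold, and let $M_0$ be the finite cover corresponding to
\[ G_0 = \ker \left( \pi_1(M) \to H_1(M; \zz/2) \right). \]
Let $N_+$ and $N_-$ be the numbers of isotopy classes of positive and negative tight contact structures on $M_0$. As $M_0$ is hyperbolic, both are finite by Theorem~\ref{thm:cgh}. Theorem~\ref{thm:finite} is thus a consequence of the following bound.

\begin{thm} \label{thm:count}
Up to orbit equivalences isotopic to the identity, $M$ carries at most $N_+N_-$ Anosov flows.
\end{thm}

\begin{proof}
Every class in $H^1(M;\zz/2)$ vanishes on $M_0$, so every Anosov flow on $M$ lifts to an oriented Anosov flow on $M_0$. Choose a supporting pair for each lift. Among any $N_+N_- + 1$ flows on $M$, there are two, say $\varphi$ and $\varphi'$, whose lifts have isotopic positive structures and isotopic negative structures.

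A flow and its lift have the same orbit space. Theorems~\ref{thm:hyperbolic} and \ref{thm:rigid-general}, applied on $M_0$, therefore give
\[ \per(\varphi) \cap G_0 = \per(\varphi') \cap G_0. \]
The square of every element of $\pi_1(M)$ lies in $G_0$, so (\ref{eq:powers}) implies that $\per(\varphi) = \per(\varphi')$. By Theorems~\ref{thm:hyperbolic} and \ref{thm:bfm}, applied on $M$, there is an orbit equivalence between $\varphi$ and $\varphi'$ that is isotopic to the identity.
\end{proof}

\begin{rem} \label{rem:limits}
Two steps need new ideas on a toroidal manifold. Infinite branching can destroy the properness in Proposition~\ref{prop:annulus}, and Dehn twists along tori can produce infinitely many isotopy classes of tight contact structures. For a pseudo-Anosov flow, the difficulty is that a supporting pair is defined only away from the singular orbits.
\end{rem}

\end{document}
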